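\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\pa}{\partial}
\numberwithin{equation}{section}
\title{Dynamical vacuum black holes from scattering data\\
with an arbitrary exponential decay rate}
\author{Claude}
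\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a subextremal Kerr black hole with surface gravity $\kappa$, and any
$\lambda>0$. We prove that all smooth scattering data on the event horizon and
at null infinity which approach Kerr at the exponential rate $\lambda$ are
attained by a vacuum spacetime settling down to Kerr. This removes the lower
bound on the rate in the construction of Dafermos, Holzegel and Rodnianski.
The spacetime is smooth outside the horizon and has a smooth null infinity.
At the horizon the metric is $C^\alpha$ for all $\alpha<\lambda/\kappa$, and
for generic data it is not $C^\alpha$ for any $\alpha>\lambda/\kappa$. If
$\lambda<\kappa/2$, the event horizon is generically a weak null singularity.
\end{abstract}

\tableofcontents

\section{Introduction}

Which radiation can a vacuum black hole emit and absorb as it settles down?
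Dafermos, Holzegel and Rodnianski \cite{DHR} approached this problem by solving
\begin{equation}\label{vac}
\Ric(g)=0
\end{equation}
backwards from data on the event horizon $\cH^+$ and on null infinity $\cI^+$.
They proposed the following picture.\footnote{This is Conjecture 1.1 of
\cite{DHR}. Numbering refers to the first arXiv version.}

\begin{conjecture*}[Scattering from slowly decaying data]
Smooth scattering data which approach Kerr at a sufficiently fast inverse
polynomial rate are attained by a vacuum spacetime that is regular away from
$\cH^+$. If $|a|<M$ and the data are generic, its Christoffel symbols are not
locally square integrable at $\cH^+$.
\end{conjecture*}

The theorem of \cite{DHR} concerns the opposite regime. For each finite order
of regularity it provides a large constant $P$ such that data decaying at the
exponential rate $P$ are attained. The constant has to beat the blue-shift at
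the horizon, and also every constant in a Gronwall estimate on the exterior.
It grows with the regularity. The authors ask for the minimal rate
\cite[\S10.3]{DHR}, and whether the rate can be taken independent of the
regularity \cite[Remark 6.1]{DHR}.

Two lines of work bear on these questions. One is \emph{linear} scattering
theory. For the scalar wave equation on Kerr, data of finite degenerate energy
can be propagated backwards \cite{DRSR}, but slow decay can make the
non-degenerate energy at $\cH^+$ infinite \cite{DRSR,DSR}. On Schwarzschild,
Masaood has constructed a scattering theory for linearised gravity \cite{Mas1}
and has studied the radiation fields of horizon-regular scalar waves
\cite{Mas2}. The other is the \emph{forward} stability problem
\cite{DHRT,KS}, for which proofs in the full subextremal range have now
appeared \cite{Hin2,Sz}. These start from regular Cauchy data and do not
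prescribe the radiation. We know of no published solution of the nonlinear
scattering problem below the threshold of \cite{DHR}. One is thus led to ask:
\begin{quotation}\noindent\itshape
Does the surface gravity obstruct the existence of the exterior spacetime, or
only the regularity of its horizon?
\end{quotation}
For exponentially decaying data we show that it only limits the regularity,
and we determine by how much.

\begin{theorem*}
Let $|a|<M$ and $\lambda>0$. All smooth scattering data on $\cH^+\cup\cI^+$
which approach Kerr at the exponential rate $\lambda$ are attained, at late
times, by a vacuum spacetime settling down to Kerr. The metric is $C^\infty$
outside the horizon and $C^\alpha$ up to it for all $\alpha<\lambda/\kappa$.
This exponent is sharp for generic data. If $\lambda<\kappa/2$, the Christoffel
symbols are generically not square integrable at $\cH^+$.
\end{theorem*}

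The precise statements are Theorems \ref{thm1} and \ref{thm2}. The data have
the full functional freedom and no symmetry, and $a$ need not be small. Thus
there is no minimal exponential rate. The rate is independent of the
regularity in the exterior, but not at the horizon. Both phenomena in the
conjecture occur for every subextremal Kerr black hole. We do \emph{not} prove
the conjecture itself, since polynomial rates are beyond our method.

\subsection{Brief overview}

\subsubsection{The setup}
We first construct a metric which attains the data and whose Ricci tensor
vanishes to infinite order at $\cH^+$, at $\cI^+$ and at timelike infinity.
We then correct it. The correction carries arbitrarily strong weights, so a
crude energy estimate controls it. In particular no null condition is needed,
even when the horizon is singular. The idea of expanding in powers of
$e^{-\lambda t}$ until a crude estimate applies goes back at least to
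Duyckaerts and Merle \cite{DM}. Formal solutions of \eqref{vac} are corrected
in a similar spirit by Hintz \cite{Hin1}.

\subsubsection{Gaining decay in time}
Suppose that the error decays at the rate $\mu$ and vanishes to infinite order
at both boundaries. We remove it by solving the linearised equations backwards
on exact Kerr. The new error decays at the rate $\mu+\lambda$. This step may
lose any number of derivatives. Its one deep input is the mode stability and
the high energy estimates of H\"afner, Hintz and Vasy \cite{HHV}, which build
on \cite{Whi,AHW}.

\subsubsection{The equations near the horizon}
The linear solution is regular at the \emph{past} horizon. Near $\cH^+$ it
therefore contains a wave of size $e^{-\mu u}=|U|^{\mu/\kappa}$, where $U$ is
the Kruskal coordinate. The new error then vanishes only to finite order at
$\cH^+$, and this has to be repaired before the next step. To leading order,
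the metric near each horizon generator is a plane wave with a Rindler factor.
The linearised equations around it can be integrated with no restriction on
the exponents. Unlike the transport equations for transversal derivatives
along $\cH^+$, they involve no blue-shift loss.

\subsubsection{The singularity}
Consider two solutions with the same data on $\cH^+$. If both are more regular
than expected, the wave $e^{-\lambda u}$ is missing from their difference. A
separated mode of the Teukolsky equation carries this information to $\cI^+$,
where it becomes a non-generic condition on the data. This is a nonlinear
version of the transmission arguments of \cite{DSR,Mas2}.

\subsection{Outline of the paper}
Sections \ref{sec:set} and \ref{sec:norms} fix the geometry and the function
spaces. Section \ref{sec:eq} treats the equations near the horizon, and
Section \ref{sec:data} the data. The theorems are stated in Section
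\ref{sec:thms} and proved in Sections \ref{sec:pf1} and \ref{sec:pf2}.

\subsection{Future directions and other comments}
Polynomial rates would require a different argument, since no finite number of
our steps would reach the range of the crude estimate. The extremal case,
which \cite{DHR} covers for fast rates, is excluded here. We do not claim
uniqueness. Finally, weak null singularities in vacuum were constructed
locally by Luk \cite{Luk}, and finite differentiability of event horizons is
known from the Robinson--Trautman family \cite{CS}. It would be interesting to
prove that our singular horizons admit no $W^{1,2}$ extension in any
differentiable structure.

\section{The geometric setting}\label{sec:set}

Let $g_\circ$ be the Kerr metric with $|a|<M$ on $\mathcal M=\{r>r_+\}$, in
Boyer--Lindquist coordinates. Put $T=\pa_t$ and
\[
\Delta=r^2-2Mr+a^2,\quad \kappa=\frac{r_+-M}{r_+^2+a^2},\quad
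\frac{dr^*}{dr}=\frac{r^2+a^2}{\Delta},\quad u=t-r^*,\quad v=t+r^*.
\]
\emph{Except in Section \ref{sec:thms}, we scale the metric so that
$\kappa=1$.}

\subsection{The near region}
For $r$ close to $r_+$ we use the co-rotating angles
$\vartheta=(\theta,\phi-at/(r_+^2+a^2))$ and the function
$\varrho=e^{\kappa(v-u)}$. The latter is a smooth function of $r$ with a simple
zero at $r_+$. We extend it to a positive function of $r>r_+$ which equals $1$
for large $r$. The chart $(v,\varrho,\vartheta)$ is regular at $\cH^+$, and
$(u,\varrho,\vartheta)$ is regular at the past horizon $\cH^-$.

The symbols $\pa_u,\pa_v,\pa_A$ refer to the chart $(u,v,\vartheta)$, and
indices $a,b$ range over $u,v$. The horizon Killing field is $K=\pa_u+\pa_v$.
The Boyer--Lindquist form of the metric gives
\begin{equation}\label{kerr}
g_\circ=-c\varrho\,du\,dv+\gamma_\circ+O(\varrho^2)\,dx^adx^b
+O(\varrho)\,dx^ad\vartheta^A+O(\varrho)\,d\vartheta^Ad\vartheta^B .
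\end{equation}
Here $c=c(\theta)>0$, $\gamma_\circ$ is the metric of a horizon section, and
all coefficients are smooth in $(\varrho,\vartheta)$.

\subsection{Frames and the time function}
In the near region, \emph{frame components} are taken with respect to
\begin{equation}\label{frame}
\pa_u,\qquad \pa_v,\qquad \varrho^{1/2}\pa_A ,
\end{equation}
and $\mathfrak D$ denotes any of $\pa_u,\pa_v,\pa_A$.

The outgoing Kerr chart $(u,r,\theta,{}^*\phi)$ covers $r\ge r_+$ and includes
$\cH^-$. We associate to it Cartesian coordinates with time $u+r$ and radius
$r$. Outside the near region, frame components are Cartesian components and
$\mathfrak D$ denotes Cartesian derivatives.

We fix a hyperboloidal time function $\tau$, the sum of $t$ and a function of
$r$. We require that $\tau-v$ is smooth at $r_+$, that $\tau-u$ is smooth in
$1/r$ at infinity, and that $g_\circ^{-1}(d\tau,d\tau)\le -c_0r^{-2}$ for a
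constant $c_0>0$.

\section{The norms}\label{sec:norms}

\begin{definition}
Let $\alpha,\mu\in(-\infty,\infty]$.
\begin{enumerate}
\item A function belongs to $\cO^{\alpha,\mu}$ if, on some region
$\{\tau\ge\tau_1\}$,
\[
|\mathfrak D^jf|\le C\varrho^{\alpha'}e^{-\mu'\tau}r^{-p}
\qquad\text{for all } j,\ p,\ \alpha'<\alpha,\ \mu'<\mu ,
\]
with $C$ depending on $j,p,\alpha',\mu'$. A tensor belongs to
$\cO^{\alpha,\mu}$ if its frame components do.
\item A symmetric $2$-tensor $h$ belongs to $\cR^{\alpha,\mu}$ if
$h\in\cO^{\alpha+1,\mu}$ and its coordinate components in the near region
satisfy
\[
h_{AB}\in\cO^{\alpha,\mu},\quad h_{vA}\in\cO^{\alpha+\frac12,\mu},\quad
h_{uv},h_{vv},h_{uA}\in\cO^{\alpha+1,\mu},\quad h_{uu}\in\cO^{\alpha+2,\mu}.
\]
\item A tensor belongs to $\cP^\mu$ if it is smooth on a region
$\{r\ge r_+,\,u\ge u_1\}$ of the outgoing chart, and its Cartesian components
and all their derivatives are $O(e^{-\mu'u}r^{-p})$ for all $p$ and
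$\mu'<\mu$.
\item $\cS^\mu$ is the space of functions, or tensors on $S^2$, depending on
$(s,\vartheta)\in[s_1,\infty)\times S^2$, all of whose derivatives are
$O(e^{-\mu's})$ for all $\mu'<\mu$.
\end{enumerate}
\end{definition}

Metric perturbations will lie in the classes $\cR$, and Ricci tensors in the
classes $\cO$. Since $e^{-u}=\varrho e^{-v}$ in the near region, we have
$\cP^\mu\subset\cO^{\mu,\mu}$. Conversely, an element of $\cO^{\infty,\mu}$
that is cut off to $\{\tau\ge\tau_1\}$ belongs to $\cP^\mu$.

In the chart $(v,\varrho,\vartheta)$ the coordinate fields are $K$,
$-\varrho^{-1}\pa_u$ and $\pa_A$. Hence the components of
$h\in\cR^{\alpha,\mu}$ in this chart lie in $\cO^{\alpha,\mu}$. For $\alpha>0$
they vanish on $\cH^+$ and are of H\"older class $C^{\alpha'}$ up to $\cH^+$
for every $\alpha'<\alpha$.

We use Borel summation in two forms. If $h_j\in\cR^{\alpha_j,\mu}$ on a fixed
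region and $\alpha_j\uparrow\infty$, we cut $h_j$ off to
$\varrho\le\epsilon_j$, with $\epsilon_j\to0$ fast. If
$h_j\in\cR^{\alpha,\mu_j}$ and $\mu_j\uparrow\infty$, we cut $h_j$ off to
$\tau\ge T_j$, with $T_j\to\infty$ fast. In either case the sum converges, and
it differs from $\sum_{j<J}h_j$ by an element of the class of $h_J$.

\begin{lemma}\label{lem:int}
Work on a quadrant $\{u-v\ge y_0,\ v\ge v_0\}$, with $\vartheta$ as a
parameter. Let $\alpha\in\mathbb R$, $\mu\in(-\infty,\infty]$ and $\delta>0$.
\begin{enumerate}
\item The operators $\pa_u$ and $\pa_v$ map $\cO^{\alpha,\mu}$ onto itself.
If $\alpha>0$, then $\pa_u$ is bijective, with inverse $-\int_u^\infty du'$.
\item Let $\Theta=\Theta_udu+\Theta_vdv\in\cO^{\alpha,\mu}$ and
$d\Theta\in\cO^{\alpha+\delta,\mu}$. Then
$\Theta-df\in\cO^{\alpha+\delta,\mu}$ for some $f\in\cO^{\alpha,\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
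The weight is $e^{-\alpha'u+(\alpha'-\mu')v}$. To invert $\pa_u$, integrate
from $u=\infty$ if $\alpha>0$, and from $u-v=y_0$ otherwise. To invert
$\pa_v$, integrate at fixed $u$. If $\alpha<\mu$, start from $v=u-y_0$ and
take $\alpha'<\mu'$. If $\alpha\ge\mu$, start from $v=v_0$ and take
$\alpha'>\mu'$. In each case the weight decreases exponentially from the
evaluation point towards the starting point, so it is preserved. The same
holds for derivatives.

For the second part, solve $\pa_uf_1=(d\Theta)_{uv}$ in
$\cO^{\alpha+\delta,\mu}$. After subtracting $f_1dv$ we may assume that
$\Theta$ is closed. If $\mu>0$, integrate $\Theta$ along $K$ from infinity.
If $\mu\le0<\alpha$, integrate along $\pa_u$ from infinity. If
$\alpha,\mu\le0$, integrate from the corner of the quadrant, first along $K$
and then along $\pa_u$. Each choice gives a primitive in $\cO^{\alpha,\mu}$.
\end{proof}

\section{The equations near the horizon}\label{sec:eq}

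\subsection{The model}
Let $\gamma(v)$ be a family of metrics on $S^2$ with
$\gamma-\gamma_\circ\in\cS^\lambda$. Put $\chi=\frac12\pa_v\gamma$ and
$\cA=(\det\gamma/\det\gamma_\circ)^{1/2}$. Traces and contractions on $S^2$
refer to $\gamma$. We assume the Raychaudhuri equation
\begin{equation}\label{ray}
\pa_v\tr\chi-\tr\chi+|\chi|^2=0
\end{equation}
and define
\[
\bar g=-c\varrho\,du\,dv+\gamma .
\]
To \emph{freeze} an expression means to drop all angular derivatives, so that
$\vartheta$ becomes a parameter in the coefficients.

Consider a metric
$g^{(2)}+\gamma_{AB}(d\vartheta^A+\beta^A)(d\vartheta^B+\beta^B)$ whose
coefficients depend only on $(u,v)$. Put $J_a=\gamma^{-1}\pa_a\gamma$. Up to
terms quadratic in the $1$-forms $\beta^A$, its Ricci tensor in the horizontal
and vertical frame is given by the usual Kaluza--Klein formulae
\begin{equation}\label{KK}
\begin{gathered}
R_{ab}=R^{(2)}_{ab}-\nabla_a\nabla_b\log\cA-\tfrac14\tr(J_aJ_b),\\
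R^A{}_B=-\frac1{2\cA}\nabla^a(\cA J_a)^A{}_B,\qquad
R_{aA}=\frac1{2\cA}\nabla^b\big(\cA\gamma_{AB}(d\beta^B)_{ab}\big).
\end{gathered}
\end{equation}
Hence the frozen Ricci tensor of $\bar g$ vanishes by \eqref{ray}. Let
$\mathsf N$ be the frozen linearisation of $\Ric$ at $\bar g$. Let $\mathsf B$
be $\varrho$ times the frozen Bianchi operator
$S\mapsto\operatorname{div}S-\frac12d(\operatorname{tr}_{\bar g}S)$ of $\bar g$.
Then $\mathsf B\mathsf N=0$.

\begin{lemma}\label{lem:freeze}
Let $0<\delta\le\min(\alpha,\frac12)$ and $\mu>0$. Suppose that the frame
components of $\varrho^{-1}g$ are uniformly non-degenerate and bounded with
all $\mathfrak D$-derivatives, and that
$\varrho^{-1}(g-\bar g)\in\cO^{\delta,0}$. Then, in the near region:
\begin{enumerate}
\item If $h\in\cR^{\alpha,\mu}$, then
$\Ric(g+h)-\Ric(g)-\mathsf Nh\in\cO^{\alpha+\delta,\mu}$. The same holds for
the covariant derivatives of the Riemann tensor, with one index raised, and
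their frozen linearisations at $\bar g$.
\item If $\Ric(g)\in\cO^{\alpha,\mu}$, then
$\mathsf B\Ric(g)\in\cO^{\alpha+\delta,\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frame \eqref{frame} has constant structure coefficients, and the frame
derivatives of $\log\varrho$ are constant. By the Koszul formula, the
connection coefficients of $g$ in this frame are universal smooth functions of
the frame components of $\varrho^{-1}g$ and their frame derivatives. The same
is then true of the curvature and its covariant derivatives. An angular frame
derivative is $\varrho^{1/2}\pa_A$, so it gains $\varrho^{1/2}$. The first
claim now follows from Taylor's formula, and the second from the contracted
Bianchi identity for $g$.
\end{proof}

\subsection{The linearised equations}
Consider perturbations
\begin{equation}\label{hform}
h=h_{AB}\,d\vartheta^Ad\vartheta^B-2c\varrho w\,du\,dv
+2\gamma_{AB}b^B\,dv\,d\vartheta^A,\qquad z_{AB}=\pa_uh_{AB}.
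\end{equation}
Let $D_v$ be the $v$-derivative of components in a $\gamma$-orthonormal frame
satisfying $\pa_ve_A=-\chi_A{}^Be_B$. For $\bar g$ we have $J_u=0$,
$\Gamma^u_{uu}=-1$, $\Gamma^v_{vv}=1$ and $\bar g^{uv}=-2/(c\varrho)$.
Linearising \eqref{KK}, we find for $S=\mathsf Nh$ that
\begin{align}
S_{uu}&=-\tfrac12(\pa_u+1)\tr z,\label{N1}\\
c\varrho S_{AB}&=(2D_v+\tr\chi)z_{AB}+\chi_{AB}\tr z,\label{N2}\\
S_{uv}&=-2\pa_u\pa_vw-\tfrac12\pa_v\tr z-\tfrac12\chi\cdot z,\label{N3}\\
\Theta_A[S]&:=\cA(-S_{uA}du+S_{vA}dv)
=d\big(\cA\gamma_{AB}(c\varrho)^{-1}\pa_ub^B\big).\label{N4}
\end{align}
By \eqref{KK}, formula \eqref{N2} holds for every $h$ with $h_{uu}=0$.
Equation \eqref{N1} and the trace of \eqref{N2} combine to
\begin{equation}\label{N5}
\Theta[S]:=e^u\cA\big(-2S_{uu}\,du+\tfrac12c\varrho\,\gamma^{AB}S_{AB}\,dv\big)
=d(e^u\cA\tr z).
\end{equation}
For a general symmetric tensor $S$, the $u$-, $A$- and $v$-components of
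$\mathsf BS$ are, up to factors bounded above and below,
\begin{equation}\label{bianchi}
\begin{gathered}
e^{-u}\,d\Theta[S],\qquad d\Theta_A[S],\\
4\pa_uS_{vv}+4\tr\chi\,S_{uv}+2c\varrho\,\chi^{AB}S_{AB}
+(\pa_v-1)(c\varrho\,\gamma^{AB}S_{AB}).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:model}
Let $0<\alpha<\infty$, $0<\mu\le\infty$ and $\delta>0$.
\begin{enumerate}
\item If $S\in\cO^{\alpha,\mu}$ and $\mathsf BS\in\cO^{\alpha+\delta,\mu}$,
there is $h\in\cR^{\alpha,\mu}$ of the form \eqref{hform} with
$\mathsf Nh-S\in\cO^{\alpha+\delta,\mu}$.
\item Suppose that $\alpha<\mu$, that $\mathsf BS=0$, and that the frame
components of $S$ are $\varrho^\alpha$ times functions of $(v,\vartheta)$ in
$\cS^\mu$. If $\alpha$ is an integer and $S_{aA}=0$, then $\mathsf Nh=S$ has a
solution with $b=0$ and $h_{AB},w\in\varrho^\alpha\cS^\mu$. If
$\alpha+\frac12$ is an integer and only the $S_{aA}$ are non-zero, it has a
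solution with $h_{AB}=w=0$ and $b\in\varrho^{\alpha+1/2}\cS^\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Theta[S]\in\cO^{\alpha-1,\mu-1}$ and
$\Theta_A[S]\in\cO^{\alpha-1/2,\mu}$. By \eqref{bianchi}, their exterior
derivatives are better by a factor $\varrho^\delta$. Lemma \ref{lem:int}
therefore solves \eqref{N5} and \eqref{N4} up to admissible errors, with
$\tr z\in\cO^{\alpha,\mu}$ and $\pa_ub\in\cO^{\alpha+1/2,\mu}$.

The trace-free part of \eqref{N2} prescribes $D_v(\cA^{1/2}\hat z)$, and we
solve it in $\cO^{\alpha,\mu}$. We recover $h_{AB}$ and $b$ by integrating in
$u$, and then solve \eqref{N3} for $w\in\cO^{\alpha,\mu}$. Now all frame
components of $S'=\mathsf Nh-S$ except possibly $S'_{vv}$ lie in
$\cO^{\alpha+\delta,\mu}$. Since $\mathsf BS'=-\mathsf BS$, the last expression
in \eqref{bianchi} gives $\pa_uS'_{vv}\in\cO^{\alpha+\delta,\mu}$. As
$S'_{vv}\to0$ for $u\to\infty$, also $S'_{vv}\in\cO^{\alpha+\delta,\mu}$.

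In the second case the $1$-forms are closed. We perform all integrations from
infinity, along $K$ for the $1$-forms. The integrals along $\pa_v$ converge
because $\alpha<\mu$. The form $\Theta[S]$ is non-zero only if $\alpha$ is an
integer, and then $\mu>1$, so its integral converges too. Every step preserves
the form $\varrho^\beta f(v,\vartheta)$, and no errors arise.
\end{proof}

\section{Scattering data and the first approximation}\label{sec:data}

\subsection{Scattering data sets}
\begin{definition}\label{def:data}
A scattering data set of rate $\lambda>0$ is a pair $(\hat\gamma,\Xi)$ as
follows.
\begin{enumerate}
\item $\hat\gamma(v)$, $v\ge0$, is a smooth family of metrics on $S^2$ with
the area form of $\gamma_\circ$, and $\hat\gamma-\gamma_\circ$ and all its
derivatives are $O(e^{-\lambda v})$.
\item $\Xi(u)$, $u\ge0$, is a smooth family of symmetric $2$-tensors on $S^2$,
trace-free for the round metric $\mathring\gamma$, and $\Xi$ and all its
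derivatives are $O(e^{-\lambda u})$.
\end{enumerate}
We denote the Fr\'echet space of all such $\Xi$ by $\mathcal D_\lambda$.
\end{definition}

These are the free data of \cite{DHR}. The metric $\gamma=\Phi^2\hat\gamma$
satisfies \eqref{ray} if
$\pa_v^2\Phi-\pa_v\Phi+\frac18|\pa_v\hat\gamma|^2_{\hat\gamma}\Phi=0$. We take
the solution of the Volterra equation
\[
\Phi(v)=1-\frac18\int_v^\infty(1-e^{v-s})\,
|\pa_s\hat\gamma|_{\hat\gamma}^2\,\Phi(s)\,ds .
\]
It is positive for large $v$, and $\gamma-\gamma_\circ\in\cS^\lambda$. This
fixes the model $\bar g$.

\subsection{Determining the geometry: the horizon}\label{sec:hor}
We start with $g=g_\circ+(\gamma-\gamma_\circ)$ in the near region. Consider
any metric whose difference from $g_\circ$ is smooth in $\varrho$ in the chart
$(v,\varrho,\vartheta)$, with values in $\cS^\lambda$. The same is then true
of its Ricci tensor. So the frame components of the Ricci tensor have
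expansions in $\varrho^{1/2}$ with coefficients in $\cS^\lambda$. Only
half-integer powers occur in the mixed components, and only integer powers in
the others.

For our $g$ the term of order zero is the frozen Ricci tensor of $\bar g$,
which vanishes. Suppose that the leading term $S$ has order $\alpha<\lambda$.
Lemma \ref{lem:freeze}, with $\delta=\frac12$, gives $\mathsf BS=0$. The second
part of Proposition \ref{prop:model} provides $h$ with $\mathsf Nh=-S$. This
$h$ is polynomial in $\varrho$ in the chart $(v,\varrho,\vartheta)$, and
$\Ric(g+h)$ has order at least $\alpha+\frac12$. After finitely many steps the
Ricci tensor lies in $\cO^{\lambda,\lambda}$.

\subsection{Determining the geometry: null infinity}
The cuts $u=\mathrm{const}$ of $\cI^+$ determine Bondi--Sachs coordinates
$(u_B,r_B,\vartheta_B)$ for Kerr. They differ from $(u,r,\theta,{}^*\phi)$ as
follows: $u_B-u$, $r_B/r-1$ and the difference of the angles are
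$T$-invariant, are smooth in $1/r$, and vanish at $1/r=0$. In this gauge
$g^{-1}(du_B,du_B)=0$ and
$g_{AB}=r_B^2(\mathring\gamma+C/r_B+\dots)_{AB}$, where $C$ is the shear. Let
$C_\circ$ be the shear of Kerr.

We recall the classical description of formal vacuum solutions in powers of
$1/r_B$ \cite{BBM,Sachs,MW,GN}. Let $X_1,X_2,\dots$ be the mass aspect, the
angular momentum aspect, and the trace-free parts of the coefficients of
$r_B^{-3},r_B^{-4},\dots$ in $r_B^{-2}g_{AB}$. The trace-free part of the
coefficient of $r_B^{-2}$ is zero. The vacuum equations express all remaining
coefficients as universal polynomials in $C$, the $X_j$ and their derivatives.
They then reduce to
\[
\pa_{u_B}X_j=F_j(C,X_1,\dots,X_{j-1}),
\]
where $F_j$ is a universal polynomial in its arguments and their derivatives.

For the Kerr values $C_\circ,X_j^\circ$ all $F_j$ vanish. We put
$C=C_\circ+\Xi$ and, inductively, $X_j=X_j^\circ-\int_{u_B}^\infty F_j$. Then
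every coefficient differs from its Kerr value by an element of $\cS^\lambda$.
We Borel sum these differences in $1/r_B$, keeping the vanishing components of
the gauge equal to zero. The Ricci tensor of the resulting metric decays
faster than any power of $r$, with values in $\cS^\lambda$.

\subsection{The first approximation}
Cut off the two perturbations in $r$ so that their supports are disjoint, and
add them to $g_\circ$. We obtain a metric $g_\flat$ on a region
$\{\tau\ge\tau_1\}$ with
\begin{equation}\label{flat}
\Ric(g_\flat)\in\cO^{\lambda,\lambda}.
\end{equation}
In the near region $g_\flat$ depends only on $\hat\gamma$. Near infinity, the
Cartesian components of $r(g_\flat-g_\circ)$ are smooth functions of $1/r$ with
values in $\cS^\lambda$.

We call $g$ \emph{admissible} if $g-g_\flat\in\cR^{\lambda,\lambda}$. From now
on
\[
\delta=\min(\lambda,\tfrac12).
\]
Admissible metrics satisfy the hypotheses of Lemma \ref{lem:freeze} with this
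$\delta$.

\section{The main theorems}\label{sec:thms}

In this section $\kappa$ is arbitrary. Regularity at $\cH^+$ refers to the
chart $(v,\varrho,\vartheta)$.

\begin{theorem}[Existence]\label{thm1}
Let $|a|<M$ and $\lambda>0$, and let $(\hat\gamma,\Xi)$ be a scattering data
set of rate $\lambda$. There are $\tau_0$ and a $C^\infty$ vacuum metric $g$ on
$\mathcal M\cap\{\tau\ge\tau_0\}$ with the following properties.
\begin{enumerate}
\item The level sets of $\tau$ are spacelike. For all $j$ and
$\lambda'<\lambda$,
\[
|\mathfrak D^j(g-g_\circ)|\le C_{j,\lambda'}\,r^{-1}e^{-\lambda'\tau},
\]
with components taken in the chart $(v,\varrho,\vartheta)$ in the near region
and in Cartesian coordinates elsewhere.
\item The metric extends to $\cH^+$ as a Lorentzian metric of class $C^\alpha$
for every $\alpha<\lambda/\kappa$. The boundary $\cH^+$ is null and generated
by $K$, and $\nabla_KK\to\kappa K$ there. In particular it is future complete.
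The metric induced on its sections is conformal to $\hat\gamma(v)$.
\item The metric $r^{-2}g$ extends smoothly to a future complete $\cI^+$, with
shear $C_\circ+\Xi$. The past of $\cI^+$ is $\mathcal M\cap\{\tau\ge\tau_0\}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sharpness]\label{thm2}
Fix $|a|<M$, $\lambda>0$ and $\hat\gamma$. There is a meagre subset of
$\mathcal D_\lambda$ such that, for every $\Xi$ outside it, the metric
constructed in the proof of Theorem \ref{thm1} has the following properties in
every neighbourhood of every section $\{v=\mathrm{const}\}$ of
$\cH^+\cap\{\tau>\tau_0\}$.
\begin{enumerate}
\item It is not $C^\alpha$ for any $\alpha>\lambda/\kappa$.
\item If $\lambda<\kappa/2$, then $\pa_\varrho g_{AB}\notin L^2$. Hence the
Christoffel symbols are not square integrable.
\item If $n\ge0$ and $\lambda<(n+2)\kappa$, then $\nabla^n\mathrm{Riem}(g)$
has unbounded components.
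\end{enumerate}
\end{theorem}

The last statement is tensorial, so it survives any $C^1$ change of chart. In
particular, the curvature generically blows up at the horizon whenever
$\lambda<2\kappa$.

\section{Proof of Theorem \ref{thm1}}\label{sec:pf1}

\subsection{The logic of the proof}
We alternate between the following two propositions. In both, $g$ is
admissible.

\begin{proposition}[Improving the order at the horizon]\label{prop:A}
If $\Ric(g)\in\cO^{\lambda,\mu}$ with $\lambda\le\mu\le\infty$, there is
$k\in\cR^{\lambda,\mu}$ with $\Ric(g+k)\in\cO^{\infty,\mu}$. It is supported in
the near region and depends only on the restriction of $g$ to that region.
\end{proposition}

\begin{proposition}[Improving the decay in time]\label{prop:B}
Let $\Ric(g)\in\cO^{\infty,\mu}$ with $\lambda\le\mu<\infty$. Let $F$ be
$\Ric(g)$, cut off to large $\tau$. There is
$h\in\cP^\mu\cap\cR^{\mu,\mu}$ such that
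\[
D_{g_\circ}\!\Ric(h)+F\in\cP^{\mu+\lambda},\qquad
\Ric(g+h)\in\cO^{\lambda,\mu+\lambda},
\]
and such that $h(K,X)=0$ on $\cH^-$ for all $X$ tangent to $\cH^-$.
\end{proposition}

By \eqref{flat} and Proposition \ref{prop:A}, there is an admissible
$g_1=g_\flat+k_0$ with $\Ric(g_1)\in\cO^{\infty,\lambda}$. Given $g_j$ with
$\Ric(g_j)\in\cO^{\infty,j\lambda}$, we apply Proposition \ref{prop:B} and then
Proposition \ref{prop:A}. This gives
\[
g_{j+1}=g_j+h_j+k_j,\qquad h_j\in\cR^{j\lambda,j\lambda},\quad
k_j\in\cR^{\lambda,(j+1)\lambda},\quad
\Ric(g_{j+1})\in\cO^{\infty,(j+1)\lambda}.
\]
Borel summation in $\tau$ yields an admissible metric whose Ricci tensor lies
in $\cO^{\lambda,\infty}$. One more application of Proposition \ref{prop:A},
with $\mu=\infty$, yields an admissible $g_\infty$ with
$\Ric(g_\infty)\in\cO^{\infty,\infty}$. The last step is the following.

\begin{proposition}[The correction]\label{prop:C}
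For large $\tau_0$ there is a vacuum metric $g$ on $\{\tau\ge\tau_0\}$ with
$g-g_\infty\in\cO^{\infty,\infty}$, for which $d\tau$ is timelike.
\end{proposition}

For later use we record that this metric satisfies
\begin{equation}\label{structure}
g-g_1-h_1\in\cR^{\lambda,2\lambda}.
\end{equation}

Let us deduce Theorem \ref{thm1}. The metric $g$ is admissible, which gives
the decay estimates, the H\"older regularity and the induced metric on
$\cH^+$. Neither the corrections of Section \ref{sec:hor} nor elements of
$\cR^{\lambda,\lambda}$ change $g(K,\cdot)$ or $\pa_\varrho(g(K,K))$ on
$\cH^+$. These quantities determine the limit of $\nabla_KK$, which is
therefore as in Kerr.

Near infinity, $g-g_\flat$ decays with its derivatives faster than any power
of $r$. This gives the smooth $\cI^+$ and its shear. The frame components of
$\varrho^{-1}g$ are uniformly close to those of $\varrho^{-1}g_\circ$, so every
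point is joined to large $r$, and then to $\cI^+$, by a future timelike curve.
Finally, $t$ is a time function which tends to $+\infty$ at $\cH^+$, so no
future causal curve from $\cH^+$ enters $\mathcal M$. It remains to prove the
three propositions.

\subsection{Improving the order at the horizon}
\begin{proof}[Proof of Proposition \ref{prop:A}]
Fix a quadrant in the near region. Suppose that
$\Ric(g)\in\cO^{\alpha,\mu}$ with $\alpha\ge\lambda$. By Lemma
\ref{lem:freeze}, the first part of Proposition \ref{prop:model} applies to
$S=-\Ric(g)$. It gives $h\in\cR^{\alpha,\mu}$ with
$\Ric(g+h)\in\cO^{\alpha+\delta,\mu}$.

Cutting $h$ off to $\varrho\le\epsilon$ changes it by an element of
$\cR^{\infty,\mu}$. For small $\epsilon$ it also makes $\varrho^{-1}h$ as small
as we wish. We can therefore iterate on the same quadrant, with
$\alpha=\lambda+j\delta$, and Borel sum in $\varrho$.
\end{proof}

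\subsection{A weighted energy estimate}
Put $\tilde g_\circ=\varrho^{-1}g_\circ$. Let $\nu$ be its future unit normal
to the slices $t=\mathrm{const}$, and let
$e=\tilde g_\circ+2\nu^\flat\otimes\nu^\flat$. From here to the end of Section
\ref{sec:pf1}, norms, volume forms and $\nabla$ refer to the Riemannian metric
$e$.

By \eqref{kerr}, the frame \eqref{frame} is uniformly equivalent to an
$e$-orthonormal frame, and the slices have bounded geometry. The tensors
$\nabla\tilde g_\circ$, $\nabla\nu$ and $\mathrm{Riem}(e)$ are $O(r^{-2})$ with
all derivatives. For a function $\sigma$ and a constant $P>0$, put
\[
\mathcal E[h](t_1)=\int_{t=t_1}e^{2P\sigma}\big(|\nabla h|^2+r^{-1}|h|^2\big).
\]

\begin{lemma}\label{lem:energy}
Let $\tilde g$ be a Lorentzian metric uniformly close to $\tilde g_\circ$. Let
$\sigma-t$ be a function of $r$, with $|d\sigma|$ bounded and
$\tilde g^{-1}(d\sigma,d\sigma)\le-c_1/r$ for some $c_1>0$. Let
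$\mathcal W=\tilde g^{ij}\nabla_i\nabla_j+B^i\nabla_i+V$ act on tensors, with
\[
|\nabla\tilde g|+|\nabla\nu|+|\mathrm{Riem}(e)|+|B|+|V|\le\beta/r .
\]
There is $\beta_0(P)>0$, with $\beta_0(P)\to\infty$ as $P\to\infty$, such that
for $\beta\le\beta_0(P)$ and $t_1<t_2$
\begin{equation}\label{energy}
\mathcal E[h](t_1)+P\int e^{2P\sigma}r^{-1}\big(|\nabla h|^2+|h|^2\big)
\le C\,\mathcal E[h](t_2)+\frac CP\int e^{2P\sigma}r\,|\mathcal Wh|^2 .
\end{equation}
The integrals are over $t_1<t<t_2$, and $C$ is independent of $P$ for
$P\ge1$. The estimate holds in each of the following settings:
\begin{enumerate}
\item on $\mathcal M$, if $h$ has compact support in the slab;
\item on $\{r\ge R\}$, if in addition $h=0$ at $r=R$;
\item on $\{\tau\ge\tau_0\}$, if $d\tau$ is timelike.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbb T_{ij}=\langle\nabla_ih,\nabla_jh\rangle
-\frac12\tilde g_{ij}\tilde g^{kl}\langle\nabla_kh,\nabla_lh\rangle$, with
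indices raised by $\tilde g$. Integrate the divergence of
\[
e^{2P\sigma}\big(\mathbb T^i{}_j\nu^j-\tfrac{\epsilon}{2r}|h|^2\nu^i\big),
\qquad 0<\epsilon\le1 .
\]
The flux through $r=R$ vanishes because $\nu r=0$ and $h=0$ there. The flux
through $\tau=\tau_0$ has the same sign as that through $t=t_1$. By the
assumption on $d\sigma$, the derivative of the weight contributes a term of
good sign, which is at least
$c_2Pe^{2P\sigma}r^{-1}(|\nabla h|^2+\epsilon|h|^2)$. All other terms are
bounded by
\[
Ce^{2P\sigma}\Big(|\mathcal Wh||\nabla h|+\frac\epsilon r|h||\nabla h|
+\frac\beta r\big(|\nabla h|^2+|h|^2\big)\Big).
\]
Take $\epsilon=\min(1,c_3P^2)$ with $c_3$ small, and take $\beta_0$ to be a
small multiple of $\epsilon P$. The Cauchy--Schwarz inequality gives
\eqref{energy}.
\end{proof}

\subsection{Improving the decay in time}
Let $\cB h=\operatorname{div}h-\frac12d(\operatorname{tr}h)$ and
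$\delta^*\xi=\frac12\mathcal L_{\xi^\sharp}g_\circ$, both defined with
$g_\circ$. Let $t_*$ equal $v$ near $r_+$ and $u$ near infinity. We use the
following result, rewritten in our sign conventions.

\begin{theorem}[{H\"afner--Hintz--Vasy \cite[Theorem 5.2 and \S6]{HHV}}]
\label{thm:HHV}
Let $|a|<M$. There are stationary bundle maps $Z_1,Z_2$, vanishing for large
$r$, such that the wave operator
\[
L=-2D_{g_\circ}\!\Ric+2(\delta^*+Z_1)(\cB+Z_2)
\]
has the following property on the ingoing chart $\{r\ge r_0\}$, with $r_0$
slightly less than $r_+$. For $\operatorname{Im}\omega>0$, the operator
$e^{i\omega t_*}Le^{-i\omega t_*}$ is invertible between polynomially weighted
Sobolev spaces of any sufficiently high order. Its inverse is holomorphic in
$\omega$, and is polynomially bounded in each strip
$0<\mu\le\operatorname{Im}\omega\le C$.
\end{theorem}

Shift the contour in the formula for the forward solution to
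$\operatorname{Im}\omega=\mu$, as in \cite[\S3.2]{HHV}, and apply Plancherel's
theorem. This bounds forward solutions with the weight $e^{-\mu t_*}$, with a
loss of derivatives. We now apply the isometry $(t,\phi)\mapsto(-t,-\phi)$ and
keep the name $L$ for the transformed operator.

Let $Gf$ be the solution of $Lh=f$ which vanishes at late times. It is smooth
up to $\cH^-$, and on $r\ge r_+$ it does not depend on how $f$ is extended to
$r<r_+$. On the outgoing chart put
\[
\|f\|_{\mu,n}=\sum_{j\le n}\|e^{\mu u}r^n\pa^jf\|_{L^2(r\ge r_+)},
\]
with Cartesian derivatives and measure. The reflected weight is $e^{\mu u}$
near $r_+$. Near infinity it is $e^{\mu v}$, which dominates $e^{\mu u}r^p$ for
every $p$. Hence, for all $\mu>0$, $n$ and $R$, there are $n'$ and $C$ with
\begin{equation}\label{G}
\|Gf\|_{\mu,n}\le C\|f\|_{\mu,n'}
\end{equation}
whenever $f$ is supported in $r\le R$ and vanishes at late times.

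\begin{lemma}\label{lem:G}
For all $\mu>0$ and $n$ there are $n'$ and $C$ such that \eqref{G} holds for
all smooth $f$ with compact support in $\{r\ge r_+\}$.
\end{lemma}

\begin{proof}
Take $p$ large in terms of $n$, and put $P=\mu$ and
$\sigma=u+(p/\mu)\log r$. On $r\ge R$, for large $R$, we have
$g_\circ^{-1}(d\sigma,d\sigma)\le-p/(\mu r)$. There the operator $L$ satisfies
the hypotheses of Lemma \ref{lem:energy} with $\beta=O(1/R)$. Fix $R$ so large
that the lemma applies.

Let $h'$ solve $Lh'=f$ in $r>R$, with $h'=0$ at $r=R$ and at late times. Apply
\eqref{energy} to $\mathcal L_T^jh'$ and let $t_1\to-\infty$. Since $T$ is
uniformly timelike for $r\ge R$, elliptic estimates control the spatial
derivatives. Thus every norm $\|h'\|_{\mu,j}$ over $r\ge R$, with
$j\le p-1$, is bounded by a norm $\|f\|_{\mu,j'}$. For bounded $r$ this holds
for all $j$.

Let $\eta(r)$ vanish for $r\le R+1$ and equal $1$ for $r\ge R+2$. By
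uniqueness,
\[
Gf=\eta h'+G\big((1-\eta)f-[L,\eta]h'\big).
\]
The last source is supported in $r\le R+2$, so \eqref{G} applies to it.
\end{proof}

Our sources satisfy the Bianchi identity only approximately. We correct them
by integrating along a principal null direction, a device similar to the
corrector tensor of \cite{GHZ}.

\begin{lemma}\label{lem:J}
There is a linear operator $\mathcal J$ from $1$-forms to symmetric
$2$-tensors with $\cB\mathcal J=\mathrm{Id}$. It is continuous for the family
of norms $\|\cdot\|_{\mu,n}$, $n\ge0$. It preserves $\cP^\mu$, and it preserves
compact support in $\{r\ge r_+\}$.
\end{lemma}

\begin{proof}
The field $l=\pa_r$ of the outgoing chart is geodesic for $g_\circ$. With the
connection $D$ of $g_\circ$, the tensor $S=l\otimes Y+Y\otimes l$ satisfies
\[
\operatorname{div}S=D_lY+D_Yl+(\operatorname{div}l)\,Y+(\operatorname{div}Y)\,l .
\]
Modulo $l$, the equation $\operatorname{div}S=\xi^\sharp$ is a linear ODE in
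$r$ for $Y$ modulo $l$. Once this is solved, the remaining component is a
linear ODE for $Y^r$. The Cartesian coefficients of these equations are
$O(1/r)$, so their propagators are polynomially bounded. We integrate them
from $r=\infty$ and let $\mathcal J\xi$ be the trace reversal of $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}]
\emph{Step 1: solving the equation.} We have $F\in\cP^\mu$. The Bianchi
identity for $g$ and the decay of $g-g_\circ$ give
$\cB F\in\cP^{\mu+\lambda}$.

Let $F_j$ be cut-offs of $F$ with compact support, converging to $F$ in
$\|\cdot\|_{\mu',n}$ for all $n$ and $0<\mu'<\mu$. Put
$h^{(j)}=2G(F_j-\mathcal J\cB F_j)$. The source is annihilated by $\cB$, and
$\cB\circ D_{g_\circ}\!\Ric=0$. So the $1$-form $(\cB+Z_2)h^{(j)}$ solves a
homogeneous wave equation. It vanishes at late times, hence identically. By
Lemmas \ref{lem:G} and \ref{lem:J} and Sobolev's inequality, the $h^{(j)}$
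converge to some $h\in\cP^\mu$ with
\[
D_{g_\circ}\!\Ric(h)+F=\mathcal J\cB F\in\cP^{\mu+\lambda}.
\]

\emph{Step 2: fixing the gauge.} We add terms $\mathcal L_\xi g_\circ$, with
$\xi$ cut off to the near region. This does not change the last equation. In
the chart $(u,\varrho,\vartheta)$ take
$\xi=\xi^\varrho\pa_\varrho+\xi^A\pa_A$, with coefficients depending on
$(u,\vartheta)$. By \eqref{kerr}, on $\cH^-$ we have
\[
(\mathcal L_\xi g_\circ)(K,K)=-c\,(K+1)\xi^\varrho,\qquad
(\mathcal L_\xi g_\circ)(K,\pa_A)=(\gamma_\circ)_{AB}K\xi^B
+\text{terms in }\xi^\varrho .
\]
The operator $K+1$ maps $\cS^\mu$ onto itself: integrate from infinity if
$\mu>1$, and from a finite value of $u$ if $\mu\le1$. The operator $K$ is
inverted from infinity. We can thus arrange that $h(K,K)=h(K,\pa_A)=0$ on
$\cH^-$.

Return to the chart $(u,v,\vartheta)$. There $h_{AB}$ is a smooth function of
$(\varrho,\vartheta,u)$ decaying at the rate $\mu$ in $u$. All other components
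are $\varrho$ times such functions. Now take
$\xi=\zeta(u,\vartheta)\,\pa_v$, which is smooth up to $\cH^-$ and vanishes
there. It preserves what we have arranged, and
\[
(\mathcal L_\xi g_\circ)_{uu}=-c\varrho\,\pa_u\zeta+O(\varrho^2).
\]
A suitable $\zeta\in\cS^\mu$ therefore makes $h_{uu}$ vanish to second order
in $\varrho$. Since $e^{-u}=\varrho e^{-v}$, we now have $h\in\cR^{\mu,\mu}$.

\emph{Step 3: the new error.} The frame components of
$\varrho^{-1}(g-g_\circ)$ decay at the rate $\lambda$ in $\tau$, and
$\mu\ge\lambda$. By the universal form of $\Ric$ noted in the proof of Lemma
\ref{lem:freeze},
\[
\Ric(g+h)-\Ric(g)-D_{g_\circ}\!\Ric(h)\in\cO^{\mu,\mu+\lambda}.
\]
Together with Step 1 this gives $\Ric(g+h)\in\cO^{\lambda,\mu+\lambda}$.
\end{proof}

\subsection{The correction}
\begin{proof}[Proof of Proposition \ref{prop:C}]
We write $g=g_\infty+\varrho k$ and solve
\begin{equation}\label{deturck}
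\Ric(g)=\tfrac12\mathcal L_\Upsilon g,\qquad
\Upsilon^i=g^{jl}\big(\Gamma^i_{jl}(g)-\Gamma^i_{jl}(g_\infty)\big).
\end{equation}
This is a quasilinear wave equation
\[
(\varrho^{-1}g)^{ij}\nabla_i\nabla_jk=\mathcal F(k,\nabla k)+f,
\qquad f=2\Ric(g_\infty).
\]
The function $\mathcal F$ is smooth for small $k$ and vanishes at $(0,0)$. Its
coefficients are bounded with all $\nabla$-derivatives, and those of its
linear part are $O(1/r)$. These facts use only that $g_\infty$ is admissible.
They do not require any differentiability across $\cH^+$.

Choose $\sigma=t$ for bounded $r$ and $\sigma=u+\log r+\mathrm{const}$ for
large $r$, with $\tilde g_\circ^{-1}(d\sigma,d\sigma)\le-2c_1/r$. Then
\begin{equation}\label{weight}
e^{-\sigma}\simeq\varrho^{1/2}r^{-1}e^{-\tau}.
\end{equation}
Let $\eta(\tau)$ equal $0$ for $\tau\le\tau_0-1$ and $1$ for $\tau\ge\tau_0$.
Let $f_j$ be cut-offs of $f$ with compact support which converge to $f$. On
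all of $\mathcal M$ we solve
\begin{equation}\label{cut}
\tilde g^{il}\nabla_i\nabla_lk=\eta\,\mathcal F(k,\nabla k)+\eta f_j,\qquad
\tilde g=\tilde g_\circ+\eta\big(\varrho^{-1}(g_\infty-g_\circ)+k\big),
\end{equation}
backwards in $t$, with $k=0$ at late times. The solution has compact support
on each slice. By standard local theory it continues as long as $k$ stays
small and its $H^9$ norm on slices stays bounded.

\emph{Step 1: the bootstrap.} Let $P_0\ge4$, to be fixed below. With $P=P_0$,
assume that $\sum_{i\le8}\mathcal E[\nabla^ik](t)\le1$ for $t\ge t_1$.
Sobolev's inequality on the slices and \eqref{weight} give, on the support of
$\eta$,
\begin{equation}\label{ptwise}
\sum_{i\le7}|\nabla^ik|\le C(P_0)\,\varrho^2r^{-3}e^{-P_0\tau_0}.
\end{equation}
For large $\tau_0$, the metric $\tilde g$ then satisfies the hypotheses of
Lemma \ref{lem:energy}, with $\beta$ independent of $P_0$.

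Commute \eqref{cut} with $\nabla^i$, $i\le8$. In each product, at most one
factor carries more than five derivatives of $k$. Hence
\[
|\tilde g^{lm}\nabla_l\nabla_m\nabla^ik|
\le\frac{C_8}r\sum_{i'\le9}|\nabla^{i'}k|+|\nabla^i(\eta f_j)|,
\]
with $C_8$ independent of $P_0$ once $\tau_0$ is large. Sum \eqref{energy}
over $i\le8$, and fix $P_0$ so large that the term with $C_8$ is absorbed.
We obtain
\begin{equation}\label{close}
\sum_{i\le8}\mathcal E[\nabla^ik](t)
\le C\sum_{i\le8}\int e^{2P_0\sigma}r\,|\nabla^i(\eta f_j)|^2 .
\end{equation}
Since $f\in\cO^{\infty,\infty}$, the right side tends to zero as
$\tau_0\to\infty$, uniformly in $j$. We fix $\tau_0$ so that it is at most
$\frac12$. This closes the bootstrap, and $k$ exists on all of $\mathcal M$.

\emph{Step 2: all derivatives and all weights.} We keep $\tau_0$ fixed and
argue by induction on $n\ge9$. The bound at order $n-1$ gives
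$|\nabla^ik|\le C_n/r$ on the support of $\eta$, for $i\le n-2$. After $n$
commutations, every product has at most one factor of order higher than $n-2$.
The commuted equation is therefore linear in the top norms, with coefficients
$O(1/r)$ that do not depend on $P$. So \eqref{close} holds at order $n$ for
all sufficiently large $P$, and its right side is bounded uniformly in $j$.

By the Arzel\`a--Ascoli theorem, a subsequence converges to a smooth solution
of \eqref{deturck} on $\{\tau\ge\tau_0\}$. It satisfies
$\nabla^ik=O(e^{-P\sigma})$ for all $i$ and $P$. By \eqref{weight},
$k\in\cO^{\infty,\infty}$.

\emph{Step 3: the gauge.} We first check that $d\tau$ is timelike when
$\tau_0$ is large. For bounded $r$, this follows from the closeness of $g$ to
$g_\circ$ in a chart regular at $\cH^+$; for $k$ we use \eqref{ptwise}. For
large $r$, we have $d\tau-du_B=O(r^{-2})$, and $du_B$ is null for both
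$g_\flat$ and $g_\circ$. Hence $(g^{-1}-g_\circ^{-1})(d\tau,d\tau)$ is bounded
by a small multiple of $r^{-3}$, and the claim follows.

The Bianchi identity applied to \eqref{deturck} gives
$\Box_g\Upsilon+\Ric(g)\Upsilon=0$. After multiplication by $\varrho$, this
equation is of the form treated in Lemma \ref{lem:energy}. Apply
\eqref{energy} on $\{\tau\ge\tau_0\}$ with $P$ large, and let $t_2\to\infty$.
Since $\Upsilon\in\cO^{\infty,\infty}$, we obtain $\Upsilon=0$. Hence
$\Ric(g)=0$.
\end{proof}

This completes the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}\label{sec:pf2}

\subsection{Overview of the proof}
Fix $\hat\gamma$. The restriction of $g_1$ to the near region depends only on
$\hat\gamma$, and we make the same choice for all $\Xi$. Let $g,g'$ be the
solutions with data $\Xi,\Xi'$, and put
\[
\dot g=(g_1+h_1)-(g_1'+h_1').
\]
In the near region $\dot g=h_1-h_1'$, which is smooth up to $\cH^-$. Let
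$\psi_{AB}(u,\vartheta)\in\cS^\lambda$ be the restriction of $\dot g_{AB}$ to
$\cH^-$.

Put $s_0=\lambda+i$. For a function of $u$ decaying at the rate $\lambda$, the
Laplace transform $\int^\infty e^{su}(\cdot)\,du$ is holomorphic on
$\Rea s<\lambda$. We call the function \emph{tame} if this transform extends
holomorphically to a disc around $s_0$. For tensors on the sphere, the
transform is taken with values in $L^2(S^2)$. The lower limit of integration
plays no role.

We show that extra regularity of both $g$ and $g'$ makes $\psi$ tame, and that
this forces $\Xi-\Xi'$ into a fixed meagre subspace.

\subsection{Step 1: A meagre subspace}
Let $\slashed\Delta_{-2}$ be the spin-weighted Laplacian on the unit sphere,
acting on axisymmetric functions of spin weight $-2$. It has simple
eigenvalues $-(\ell-1)(\ell+2)$, $\ell\ge2$, whose gaps tend to infinity. The
operator
\[
\mathsf A(s)=\slashed\Delta_{-2}+a^2s^2\sin^2\theta-4ias\cos\theta
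\]
is a bounded holomorphic perturbation of it, and is symmetric for the bilinear
$L^2$ pairing. For a large fixed $\ell$ it therefore has an eigenvalue $A(s)$
and a non-zero eigenfunction $Y(\theta;s)$ which are holomorphic near $s_0$.

Let $m_0=2^{-1/2}(\pa_\theta+i\pa_\phi/\sin\theta)$ and
\[
\Lambda_\Xi(s)=\int_0^\infty\!\!\int_{S^2}e^{su}\,\Xi(\bar m_0,\bar m_0)\,
Y(\theta;s)\,d\mu_{\mathring\gamma}\,du .
\]
Let $\mathcal Z\subset\mathcal D_\lambda$ be the linear subspace of those $\Xi$
for which $\Lambda_\Xi$ extends holomorphically to a disc around $s_0$.

This subspace is proper. Indeed, the real tensor $\Xi$ with
$\Xi(\bar m_0,\bar m_0)=e^{-s_0u}\,\overline{Y(\theta;s_0)}$ belongs to
$\mathcal D_\lambda$, and $\Lambda_\Xi$ has a pole at $s_0$. By Montel's
theorem, the set of $\Xi$ for which $\Lambda_\Xi$ extends to $|s-s_0|<1/j$ with
modulus at most $j$ is closed. It lies in a proper subspace, so it has empty
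interior. Hence $\mathcal Z$ and all its translates are meagre.

\subsection{Step 2: Transmission to null infinity}
\begin{lemma}\label{lem:trans}
If $\psi$ is tame, then $\Xi-\Xi'\in\mathcal Z$.
\end{lemma}

\begin{proof}
Let $(l,\underline l,m,\bar m)$ be the Kinnersley frame, which is regular in
the outgoing chart. Let $\Psi$ be the average over ${}^*\phi$ of
\[
(r-ia\cos\theta)^4\,\big(D_{g_\circ}\mathrm{Riem}(\dot g)\big)
(\underline l,\bar m,\underline l,\bar m),
\]
multiplied by a cut-off to large $u$. In the outgoing chart, the axisymmetric
Teukolsky operator of spin $-2$ is
\[
\mathfrak T=\Delta\pa_r^2-\Delta'\pa_r-2(r^2+a^2)T\pa_r
+(6r+4ia\cos\theta)T+a^2\sin^2\theta\,T^2+\slashed\Delta_{-2}.
\]
For large $u$, the function $\mathfrak T\Psi$ is obtained from
$D_{g_\circ}\!\Ric(\dot g)$ by a stationary second order operator
\cite{Teu,Wald}. Its coefficients are rational in $r$ and regular at $r_+$.

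We first estimate this source. By Proposition \ref{prop:B},
$D_{g_\circ}\!\Ric(\dot g)$ equals $D_{g_\circ}\!\Ric(g_1-g_1')-(F-F')$ modulo
$\cP^{2\lambda}$. In the near region $g_1=g_1'$, and $F=F'$ for large $\tau$.
Elsewhere the expression is quadratic in $g_1-g_\circ$ and $g_1'-g_\circ$ for
large $u$. Thus $\mathfrak T\Psi$ is smooth up to $r_+$ and decays at the rate
$2\lambda$ in $u$. Near infinity it is a power of $r$ times a smooth function
of $1/r$ with values in $\cS^{2\lambda}$.

On the other hand, $r^{-3}\Psi$ is smooth in $1/r$. The terms of order $r^4$
in $\mathfrak T\Psi$ cancel. Hence
\begin{equation}\label{source}
\mathfrak T\Psi=O(r^3e^{-\mu'u})\qquad\text{for all }\mu'<2\lambda .
\end{equation}

We next find the boundary values for large $u$. At infinity
$\dot g(\bar m,\bar m)=r^{-1}(\Xi-\Xi')(\bar m_0,\bar m_0)+O(r^{-2})$, and
derivatives in the directions $\bar m$ and $\pa_r$ gain a power of $r$. So
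$r^{-3}\Psi$ tends to the average of
$-\frac12T^2(\Xi-\Xi')(\bar m_0,\bar m_0)$.

On $\cH^-$ the vector $\underline l$ is a multiple of $K$, and $\bar m$ is
tangent to $\cH^-$. By the last assertion of Proposition \ref{prop:B}, $\cH^-$
remains null with generator $K$ under the perturbation $\dot g$. The background
has vanishing second fundamental form on $\cH^-$, and $D_KK=-K$ there. The
linearised propagation equation for the second fundamental form gives
\[
\big(D_{g_\circ}\mathrm{Riem}(\dot g)\big)(K,\pa_A,K,\pa_B)
=-\tfrac12(K+1)K\psi_{AB}.
\]
Therefore $\Psi|_{r=r_+}$ is tame.

For $s$ near $s_0$ with $\Rea s<\lambda$, put
$R(r,s)=\iint e^{su}\Psi\,Y(\theta;s)\,d\mu_{\mathring\gamma}\,du$. This
function is smooth on $[r_+,\infty)$ and solves
\begin{equation}\label{ode}
\Delta R''+\big(2s(r^2+a^2)-\Delta'\big)R'+\big(A(s)-6sr\big)R=Q(r,s).
\end{equation}
By \eqref{source}, $Q$ is holomorphic in a full disc around $s_0$, and
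$Q=O(r^3)$. The value $R(r_+,s)$ also extends to such a disc.

The point $r_+$ is a regular singular point of \eqref{ode}, with exponents $0$
and $2-s$. Since $s$ is not real, there is exactly one smooth solution with a
given value at $r_+$. Its Taylor coefficients are determined recursively, and
the remainder solves a Volterra equation, so it is holomorphic in $s$. Hence
$R(r,\cdot)$ extends to a disc around $s_0$ which is independent of $r$.

Finally, $y=r^{-3}R$ satisfies
\[
y''+\big(2s+O(r^{-1})\big)y'+O(r^{-2})\,y=O(r^{-2}).
\]
Since $\Rea s>0$, integrating towards larger $r$ and using Gronwall's
inequality shows that $y$ is bounded and $y'=O(r^{-2})$, locally uniformly in
$s$. So $\lim_{r\to\infty}y$ is holomorphic near $s_0$. For $\Rea s<\lambda$
this limit equals $-\frac12s^2\Lambda_{\Xi-\Xi'}(s)$, up to a function that is
holomorphic near $s_0$. Hence $\Xi-\Xi'\in\mathcal Z$.
\end{proof}

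\subsection{Step 3: Propagation along the horizon}
Put $h=g-g'$. In the near region $h\in\cR^{\lambda,\lambda}$, and
\eqref{structure} gives $h-\dot g\in\cR^{\lambda,2\lambda}$.

\begin{lemma}\label{lem:along}
For each fixed $v$ in the domain of both solutions, there is an invertible
bundle map $\mathcal T(v)$ on symmetric tensors over $S^2$ such that
\[
h_{AB}(u,v,\cdot)=\big(\mathcal T(v)\psi(u,\cdot)\big)_{AB}
+O(e^{-(\lambda+\delta/4)u})\qquad(u\to\infty).
\]
In particular, if $h_{AB}(\cdot,v,\cdot)$ is tame, then so is $\psi$.
\end{lemma}

\begin{proof}
Both metrics are vacuum, so $\mathsf Nh\in\cO^{\lambda+\delta,\lambda}$ by
Lemma \ref{lem:freeze}. The component $h_{uu}$ contributes to $\mathsf Nh$ only
in $\cO^{\lambda+1,\lambda}$. By \eqref{N2}, the tensor $z=\pa_uh_{AB}$
satisfies
\[
\pa_vz+\mathsf M(v)z\in\cO^{\lambda+\delta,\lambda},
\qquad \mathsf M\in\cS^\lambda .
\]
Let $\mathcal T$ be the fundamental solution with
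$\mathcal T(\infty)=\mathrm{Id}$. Integrate the equation for
$\mathcal T^{-1}z$ at fixed $u$, from $v$ to $u/2$. In the rest of the proof,
all exponents hold up to an arbitrarily small loss.

The source contributes
\[
\int_v^{u/2}e^{-(\lambda+\delta)u+\delta v'}\,dv'
=O(e^{-(\lambda+\delta/2)u}).
\]
At $v'=u/2$ we have $\varrho=e^{-u/2}$. There
$\pa_u\dot g_{AB}-\pa_u\psi_{AB}=O(e^{-(\lambda+1/2)u})$,
$\pa_u(h-\dot g)_{AB}=O(e^{-3\lambda u/2})$ and
$\mathcal T-\mathrm{Id}=O(e^{-\lambda u/2})$. Since
$\delta=\min(\lambda,\frac12)$, we conclude that
$z(u,v)=\mathcal T(v)\pa_u\psi+O(e^{-(\lambda+\delta/4)u})$. Now integrate in
$u$ from infinity.
\end{proof}

\subsection{Step 4: Conclusion}
Fix an interval $I$ with rational endpoints, and fix one of the three
conclusions of Theorem \ref{thm2}; in the third case fix also $n$. Suppose that
$g$ and $g'$ are both defined near $\cH^+\cap\{v\in I\}$, and that both violate
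this conclusion there. We claim that $h_{AB}(\cdot,v,\cdot)$ is tame for some
$v\in I$. Recall that $\varrho=e^{v}e^{-u}$.

\emph{Case 1: both metrics are $C^\alpha$ for some $\alpha>\lambda$.} At fixed
$v$, the function $h_{AB}$ is a polynomial in $e^{-u}$ up to an error
$O(e^{-\alpha u})$. Its Laplace transform is meromorphic on $\Rea s<\alpha$,
with poles only at integers. So it is holomorphic near $s_0$.

\emph{Case 2: $\lambda<\frac12$, and $\pa_\varrho g_{AB}$ and
$\pa_\varrho g'_{AB}$ lie in $L^2$.} Then
$e^{u/2}\pa_uh_{AB}\in L^2(du\,d\vartheta)$ for almost every $v$. The Laplace
transform of $\pa_uh_{AB}$ is holomorphic on $\Rea s<\frac12$. We divide it by
$s$.

\emph{Case 3: $\lambda<n+2$, and $\nabla^n\mathrm{Riem}$ is bounded for both
metrics.} Consider the component of $\nabla^n\mathrm{Riem}$ with $n+2$ entries
$\pa_u$ and the remaining entries $\pa_A,\pa_B$ in separate index pairs. It is
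$O(e^{-(n+2)u})$ for both metrics, because $\pa_u=-\varrho\pa_\varrho$ in the
regular chart.

For the frozen metrics in \eqref{KK} with $g_{uu}=0$ and $\beta^A=0$, the field
$\pa_u$ is pregeodesic, and
\[
R_{uAuB}=-\tfrac12(\pa_u-\Gamma^u_{uu})\pa_u\gamma_{AB}
+\text{terms quadratic in }\pa_u\gamma .
\]
The $\beta^A$ do not enter this component linearly, by the symmetry
$\vartheta\mapsto-\vartheta$ of the frozen problem. Since $\Gamma^u_{uu}=-1$
and $\pa_u\gamma=0$ for $\bar g$, the frozen linearisation of our component is
$-\frac12\prod_{j=0}^{n+1}(\pa_u+j)h_{AB}$, up to terms involving $h_{uu}$. By
Lemma \ref{lem:freeze},
\[
\prod_{j=0}^{n+1}(\pa_u+j)\,h_{AB}=O(e^{-\lambda''u})
\qquad\text{for some }\lambda''>\lambda .
\]
We take the Laplace transform and divide by $\prod_j(j-s)$, which does not
vanish at $s_0$.

This proves the claim. By Lemmas \ref{lem:along} and \ref{lem:trans},
$\Xi-\Xi'\in\mathcal Z$. So the data $\Xi$ whose solutions violate the given
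conclusion near $\cH^+\cap\{v\in I\}$ lie in a single translate of
$\mathcal Z$, which is meagre. Every neighbourhood of a section of $\cH^+$
contains a neighbourhood of such a set $\cH^+\cap\{v\in I\}$. Taking the union
over the countably many choices of $I$, of the conclusion and of $n$ proves
Theorem \ref{thm2}. \qed

\begin{thebibliography}{99}
\bibitem{AHW} L.~Andersson, D.~H\"afner and B.~F.~Whiting, \emph{Mode analysis
for the linearized Einstein equations on the Kerr metric: the large $a$ case},
arXiv:2207.12952.
\bibitem{BBM} H.~Bondi, M.~G.~J.~van der Burg and A.~W.~K.~Metzner,
\emph{Gravitational waves in general relativity VII}, Proc. Roy. Soc. A 269
(1962).
\bibitem{CS} P.~T.~Chru\'sciel and D.~B.~Singleton, \emph{Non-smoothness of
event horizons of Robinson--Trautman black holes}, Comm. Math. Phys. 147
(1992).
\bibitem{DHR} M.~Dafermos, G.~Holzegel and I.~Rodnianski, \emph{A scattering
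theory construction of dynamical vacuum black holes}, arXiv:1306.5364;
J. Differential Geom. 126 (2024).
\bibitem{DHRT} M.~Dafermos, G.~Holzegel, I.~Rodnianski and M.~Taylor,
\emph{The non-linear stability of the Schwarzschild family of black holes},
arXiv:2104.08222.
\bibitem{DRSR} M.~Dafermos, I.~Rodnianski and Y.~Shlapentokh-Rothman, \emph{A
scattering theory for the wave equation on Kerr black hole exteriors},
arXiv:1412.8379.
\bibitem{DSR} M.~Dafermos and Y.~Shlapentokh-Rothman, \emph{Time-translation
invariance of scattering maps and blue-shift instabilities on Kerr black hole
spacetimes}, arXiv:1512.08260.
\bibitem{DM} T.~Duyckaerts and F.~Merle, \emph{Dynamic of threshold solutions
for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).
\bibitem{GN} A.~M.~Grant and D.~A.~Nichols, \emph{Persistent gravitational
wave observables: curve deviation in asymptotically flat spacetimes}, Phys.
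Rev. D 105 (2022).
\bibitem{GHZ} S.~R.~Green, S.~Hollands and P.~Zimmerman, \emph{Teukolsky
formalism for nonlinear Kerr perturbations}, Class. Quantum Grav. 37 (2020).
\bibitem{HHV} D.~H\"afner, P.~Hintz and A.~Vasy, \emph{Linear stability of
Kerr black holes in the full subextremal range}, arXiv:2506.21183.
\bibitem{Hin1} P.~Hintz, \emph{Black hole gluing in de Sitter space}, Comm.
Partial Differential Equations 46 (2021).
\bibitem{Hin2} P.~Hintz, \emph{Nonlinear stability of subextremal Kerr black
holes}, arXiv:2606.28253.
\bibitem{KS} S.~Klainerman and J.~Szeftel, \emph{Kerr stability for small
angular momentum}, Pure Appl. Math. Q. 19 (2023).
\bibitem{Luk} J.~Luk, \emph{Weak null singularities in general relativity},
J. Amer. Math. Soc. 31 (2018).
\bibitem{MW} T.~M\"adler and J.~Winicour, \emph{Bondi--Sachs formalism},
arXiv:1609.01731.
\bibitem{Mas1} H.~Masaood, \emph{A scattering theory for linearised gravity on
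the exterior of the Schwarzschild black hole I: the Teukolsky equations},
Comm. Math. Phys. 393 (2022).
\bibitem{Mas2} H.~Masaood, \emph{On the image of the scattering map for
horizon-regular solutions of the linear scalar wave equation on the
Schwarzschild black hole exterior}, arXiv:2607.06668.
\bibitem{Sachs} R.~K.~Sachs, \emph{Gravitational waves in general relativity
VIII}, Proc. Roy. Soc. A 270 (1962).
\bibitem{Sz} J.~Szeftel, \emph{Kerr stability in the full subextremal range},
arXiv:2609.40068.
\bibitem{Teu} S.~A.~Teukolsky, \emph{Perturbations of a rotating black hole
I}, Astrophys. J. 185 (1973).
\bibitem{Wald} R.~M.~Wald, \emph{Construction of solutions of gravitational,
electromagnetic, or other perturbation equations from solutions of decoupled
equations}, Phys. Rev. Lett. 41 (1978).
\bibitem{Whi} B.~F.~Whiting, \emph{Mode stability of the Kerr black hole},
J. Math. Phys. 30 (1989).
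\end{thebibliography}

\end{document}
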